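\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{df}[theorem]{Definition}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\A{\mathbf{A}}
\def\TT{\mathbf{T}}
\def\Qbar{\overline{\Q}}
\def\Xbar{\overline{X}}
\def\Bbar{\overline{B}}
\def\Wt{\widetilde{W}}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cH{\mathcal{H}}
\def\Gal{\mathrm{Gal}}
\def\tr{\mathrm{tr}}
\def\val{\mathrm{val}}
\def\sgn{\mathrm{sgn}}
\def\vol{\mathrm{vol}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Finite Slope Eigenforms are Zariski Dense\\ at Integral Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Overconvergent cohomology attaches to a reductive group $G$, a tame level
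and a $p$-adic weight $\kappa$ a complex of infinite dimensional Banach
spaces on which $U_p$ acts compactly. The Hecke eigenclasses with nonzero
$U_p$-eigenvalue are said to have finite slope, and they make up the fibre
of the eigenvariety above $\kappa$. Eigenvarieties are now available in
great generality \cite{CM,chenevier,emerton,AS,urban,hansen}. However, a
compact operator need not have any nonzero eigenvalue, and the
constructions leave a basic question unanswered: in a given weight and
level, are there infinitely many eigenforms of finite slope? This is the
$p$-adic counterpart of the problem of the existence of infinitely many
cusp forms on a locally symmetric space (see \cite{LV}).

If $G(\R)$ is compact, the abundance of classical forms of large weight
gives a positive answer away from a countable union of hypersurfaces in
weight space. Nothing in that argument prevents the hypersurfaces from
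containing every integral weight. For elliptic modular forms of integral
weight the question was settled by Coleman \cite[Appendix I]{coleman}, and
work on the ghost conjecture has since given much finer information for
$\mathrm{GL}_2$ \cite{LTXZ,wang}. In higher rank, Ye \cite{ye} has
estimated the slopes for definite unitary groups near the boundary of
weight space. Here we answer the question in every classical weight, for
simply connected groups with discrete series, of any type and rank. We show
moreover that the eigenforms of a single weight and level satisfy no common
algebraic relation.

Let $G$ be a simply connected, almost $\Q$-simple group over $\Q$. We
assume that $G$ is unramified at $p$ and that $G_{\R}$ has an anisotropic
maximal torus. Examples are the restrictions of scalars of $\mathrm{SL}_2$,
$\mathrm{Sp}_{2g}$ and special unitary groups of CM extensions from totally
real fields, and all the definite groups, including the exceptional ones.
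Fix a tame level $K^p$. Let $\TT$ be the abstract Hecke algebra over $\Q$,
generated by the $U_p$-operators and the spherical Hecke algebras at the
good primes. A weight is a continuous character
$\kappa: T(\Z_p) \to \C_p^{\times}$, where $T$ is a maximal torus in a Borel
subgroup at $p$. Let $\rho$ be half the sum of the positive roots.

Let $Z_K$ be the finite set of central elements of $G(\Q)$ which are the
semisimple part of an element of $K^p$. It is trivial if $K^p$ is small.
Some condition on the centre is needed, since there are no forms at all
unless $\kappa$ kills the central elements of $G(\Q) \cap K^p$.

\begin{theorem} \label{thm:main}
Let $\kappa = \lambda \psi$, where $\lambda$ is an algebraic character and
$\psi$ has finite order, and suppose that $\kappa$ is trivial on $Z_K$.
Assume one of the following:
\begin{enumerate}
\item[(a)] $\lambda + \rho$ is regular (for example, $\lambda$ is dominant);
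\item[(b)] $\lambda \neq -\rho$, and $G$ is absolutely almost simple and is
not of type $E_7$, or of type $B_n$ or $C_n$ with $n$ odd.
\end{enumerate}
Then for every nonzero $f \in \TT \otimes \C_p$ there is a finite slope
eigensystem $\theta$ of weight $\kappa$ and tame level $K^p$, with nonzero
Euler--Poincar\'e multiplicity, such that $\theta(f) \neq 0$. In particular,
there are infinitely many such eigensystems, and their slopes are unbounded.
\end{theorem}

If the level may grow at one prime, no hypothesis on the weight is required.

\begin{theorem} \label{thm:all}
Let $\kappa$ be any weight, and let $\ell_0 \neq p$ be a prime whose Hecke
algebra is omitted from $\TT$. For every nonzero $f \in \TT \otimes \C_p$
there is a finite slope eigensystem $\theta$ of weight $\kappa$ with
$\theta(f) \ne 0$, whose tame level is obtained by shrinking $K^p$ at
$\ell_0$.
\end{theorem}

The proofs use neither Galois representations attached to eigenforms nor
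$q$-expansions. The trace of a Hecke operator is a finite sum over
conjugacy classes of $G(\Q)$; trace formulas of this kind are central to
\cite{urban}. In an integral weight, the term of a class $\gamma$ is an
algebraic number, and up to a root of unity it lies in the splitting field
of the centralizer of $\gamma$. The idea of exploiting the irrationality of
such traces is Coleman's. In higher rank the difficulty is that many classes
can have the same splitting field, that their coefficients involve class
numbers over which we have no control, and that at a fixed level they cannot
be separated by congruences. We overcome this by choosing the field first
and the Hecke operator afterwards. The operator lives at an auxiliary prime,
whose ideal class is chosen by means of Schur's orthogonality relations. Any
unwanted conjugacy class then produces a noncentral point of bounded height
on a torus, and the field has been selected so that there is no such point.

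The method has limits. It gives no rate of growth for the slopes, and it
does not localize at a residual eigensystem. For the weights excluded from
Theorem~\ref{thm:main}, among them $-\rho$, we prove only
Theorem~\ref{thm:all}.

\section{Overconvergent Cohomology}
\label{sec:oc}

Let $\Qbar$ be the algebraic closure of $\Q$ in $\C_p$, and write
$\Gal_E = \Gal(\Qbar/E)$. For each prime $\ell$ fix an embedding
$\Qbar \to \Qbar_{\ell}$, the given one if $\ell = p$. Let $v_{\ell}$ be the
resulting valuation, with $v_{\ell}(\ell) = 1$.

Write $K^p = K_{\Sigma} \prod K_{\ell}$, where $\Sigma$ is a finite set of
primes not containing $p$ and $K_{\ell}$ is hyperspecial for
$\ell \notin \Sigma \cup \{p\}$. For $\ell \notin \Sigma$ choose a reductive
model of $G$ over $\Z_{\ell}$, with $G(\Z_{\ell}) = K_{\ell}$ if
$\ell \ne p$, and a maximal torus $T_{\ell}$ in a Borel subgroup of this
model. Let $Y_{\ell}$ be the group of $\Q_{\ell}$-rational cocharacters of
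$T_{\ell}$. The map $y \mapsto y(\ell)$ identifies it with
$T_{\ell}(\Q_{\ell})/T_{\ell}(\Z_{\ell})$.

As $G$ is simply connected, $\rho$ is a character, the centralizer of a
regular semisimple element is a torus, and $T_{\ell}$ is an induced torus.
In particular $H^1(\Q_{\ell},T_{\ell}) = 1$. Hence an element of
$G(\Q_{\ell})$ which is geometrically conjugate to a regular element of
$T_{\ell}(\Q_{\ell})$ is conjugate to it in $G(\Q_{\ell})$.

For $\ell \notin \Sigma \cup \{p\}$, let $\cH_{\ell}$ be the spherical Hecke
algebra with rational coefficients. The Satake transform
$f \mapsto \widehat{f}$ identifies it with the invariants of the relative
Weyl group in $\Q[Y_{\ell}]$. If $\gamma \in y(\ell) T_{\ell}(\Z_{\ell})$ is
regular, then \cite[\S 4]{cartier}
\begin{equation} \label{eq:satake}
\int_{T_{\ell}(\Q_{\ell}) \backslash G(\Q_{\ell})} f(x^{-1} \gamma x)\, dx
= C_{\gamma} \cdot \widehat{f}(y),
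\end{equation}
where $\widehat{f}(y)$ is the coefficient of $y$ and $C_{\gamma} > 0$ does
not depend on $f$.

At $p$ we write $T = T_p$, denote the Borel subgroup by $B = TN$ and its
opposite by $\Bbar$, and let $I \subset G(\Z_p)$ be the preimage of
$B(\mathbf{F}_p)$. Let $X^*$ and $X_*$ be the geometric character and
cocharacter lattices of $T$, let $d$ be their rank, and let $W$ be the
absolute Weyl group. Let $Y^-$ be the monoid of $\mu \in Y_p$ with
$\la \alpha,\mu \ra \le 0$ for all positive roots $\alpha$. We call $\mu$
\emph{strict} if all these inequalities are strict. Put
$$K = K^p I, \qquad
\TT = \Q[Y^-] \otimes \bigotimes_{\ell \notin \Sigma \cup \{p\}} \cH_{\ell}.$$
The Satake transforms give an injective ring homomorphism
$f \mapsto \widehat{f}$ from $\TT$ to $\Q[\bigoplus Y_{\ell}]$. We also regard
elements of $\TT$ as functions on $G(\A_f)$. The factor at $\Sigma$ is the
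characteristic function of $K_{\Sigma}$, and $\mu \in Y^-$ corresponds to the
characteristic function $U_{\mu}$ of $I \mu(p) I$.

Extend a weight $\kappa$ to $\Bbar(\Q_p)$ by making it trivial on the
unipotent radical and on $y(p)$ for $y \in Y_p$. Choose an isomorphism of
$\Z_p$-schemes from $N$ to affine space, sending $1$ to $0$, for which the
coordinates are eigenvectors of the maximal split subtorus of $T$. Fix an
integer $s$, large in terms of $\kappa$. Let $A_{\kappa}$ be the Banach space
of functions $F: \Bbar(\Q_p) I \to \C_p$ with $F(bx) = \kappa(b) F(x)$ for
$b \in \Bbar(\Q_p)$, whose restriction to $N(\Z_p)$ is analytic on each
polydisc of radius $p^{-s}$. The monoid $\bigcup_{\mu \in Y^-} I \mu(p) I$
acts on $A_{\kappa}$ by right translation.

Let $X$ be the symmetric space of $G(\R)$ and $\Xbar$ its Borel--Serre
bordification \cite{BS}. Let $\mathcal{C}$ be the $G(\Q)$-coinvariants of the
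singular chain complex of $\Xbar \times G(\A_f)$, where $G(\A_f)$ is given the
discrete topology. For a level $K' = K'^p I$, define $H_*(K',A_{\kappa})$ to be
the homology of $\mathcal{C} \otimes_{K'} A_{\kappa}$. A double coset
$K' g K' = \coprod K' g_i$, with $g_p$ in the monoid, acts by
$$c \otimes F \mapsto \sum_i c g_i^{-1} \otimes g_i F.$$
We normalize Haar measure by $\vol(K) = 1$, and let the characteristic function
of $K'gK'$ act as $\vol(K')$ times this operator. If $K'$ is normal in $K$,
then $H_*(K,A_{\kappa})$ is a direct summand of $H_*(K',A_{\kappa})$, and a
$K$-biinvariant function acts through the projection to this summand. The
finite slope part of the homology is independent of $s$, and is dual to that of
the cohomology with coefficients in distributions \cite{urban,hansen}.

\begin{df}
A finite slope eigensystem of weight $\kappa$ and tame level $K^p$ is a
homomorphism $\theta: \TT \to \C_p$, with $\theta(U_{\mu}) \ne 0$ for all
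$\mu \in Y^-$, whose generalized eigenspace $H_*(K,A_{\kappa})_{\theta}$ is
nonzero. Its Euler--Poincar\'e multiplicity is
$$m(\theta) = \sum_i (-1)^i \dim H_i(K,A_{\kappa})_{\theta}.$$
\end{df}

If $\theta(U_{\mu}) \ne 0$ for one strict $\mu$, then the same holds for every
$\mu' \in Y^-$, because $k \mu - \mu' \in Y^-$ for large $k$.

\section{Generic Tori}

Let $\cA$ be the automorphism group of the root system. It acts on $X_*$ and
contains $W$ as a normal subgroup. A \emph{marking} of a maximal $\Q$-torus
$S \subset G$ is an isomorphism $S_{\C_p} \to T_{\C_p}$ given by conjugation in
$G(\C_p)$. It identifies the cocharacters of $S$ with $X_*$, so that the Galois
action becomes a homomorphism $\tau: \Gal_{\Q} \to \cA$, and
\begin{equation} \label{eq:points}
S(\Q) = \{ t \in X_* \otimes \Qbar^{\times} \ : \
\sigma(t) = \tau(\sigma)^{-1} t \text{ for all } \sigma \in \Gal_{\Q} \}.
\end{equation}
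Here $\sigma$ acts on the second factor and $\tau(\sigma)$ on the first. The
composite $\Gal_{\Q} \to \cA/W$ depends only on $G$. Let $E_0$ be the fixed field
of its kernel, and let $\Wt \subset \cA$ be the preimage of its image. The
$W$-module $X_* \otimes \C$ is a sum of pairwise nonisomorphic irreducible
modules, which $\Wt$ permutes transitively because $G$ is almost $\Q$-simple.
Thus $\Wt$ acts absolutely irreducibly on $X_* \otimes \Q$.

We say that $S$ is \emph{generic over} a number field $E$ if
$\tau(\Gal_E) \supset W$. In that case $\tau(\Gal_{\Q}) = \Wt$.

Let $\val_{\ell}: X_* \otimes \Qbar^{\times} \to X_* \otimes \Q$ be the map
induced by $v_{\ell}$. For $\ell \notin \Sigma$, our embedding of $\Qbar$
identifies the geometric cocharacters of $T_{\ell}$ with $X_*$, canonically up
to $W$. We fix such an identification, the identity if $\ell = p$. If
$t \in S(\Q)$ is conjugate in $G(\Q_{\ell})$ to an element of
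$y(\ell) T_{\ell}(\Z_{\ell})$, then $\val_{\ell}(t) \in W y$.

The following construction is that of Prasad and Rapinchuk \cite{PR}.

\begin{lemma} \label{lem:exist}
Let $E$ be a number field and $R$ a finite set of primes outside $\Sigma$.
There is a maximal torus $S$ which is generic over $E$, anisotropic over $\R$,
and $G(\Q_{\ell})$-conjugate to $T_{\ell}$ for each $\ell \in R$.
\end{lemma}

\begin{proof}
Enlarge $E$ so that it splits some maximal $\Q$-torus, and identify $W$ with
the Weyl group of that torus. Choose distinct primes $\ell_w \notin R$, indexed
by $w \in W$, which split completely in $E$. The split group $G_{\Q_{\ell_w}}$
has an unramified maximal torus on which Frobenius acts through $w$. At each of
the places $\infty$, $\ell \in R$ and $\ell_w$, take a regular semisimple element
of the Lie algebra whose centralizer is the prescribed local torus. Nearby
elements have conjugate centralizers, so weak approximation in $\mathrm{Lie}\, G$
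gives a torus $S$ with all these local types. The subgroup $\tau(\Gal_E)$ of $W$
meets every conjugacy class, and is therefore all of $W$.
\end{proof}

\begin{lemma} \label{lem:fixed}
Let $S$ be generic over $\Q$, and let $\gamma \in S(\Q)$ be regular and of
infinite order. If $S(\R)$ is not compact, then $\gamma$ has no fixed point in
$\Xbar$. If $S(\R)$ is compact, then $\gamma$ has exactly one. It lies in $X$,
and $\det(1 - d\gamma) > 0$ there.
\end{lemma}

\begin{proof}
By irreducibility, $S$ has no nontrivial proper $\Q$-subtorus. So the powers of
$\gamma$ are Zariski dense in $S$. If $\gamma$ fixed a boundary point, then
$\gamma$, and hence $S$, would lie in a proper $\Q$-parabolic subgroup. This would
give $S$ a nontrivial rational character, whereas $(X^*)^W = 0$.

If $\gamma$ fixes a point of $X$, then every complex character of $S$ has
absolute value one at $\gamma$. By density, complex conjugation acts as $-1$ on
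the characters, so $S(\R)$ is compact. Conversely, a compact $S(\R)$ fixes a point
of $X$. As $\gamma$ is regular and its centralizer lies in the stabilizer,
$d \gamma$ is an orthogonal map without the eigenvalue $1$. Thus
$\det(1 - d\gamma) > 0$. The fixed set is geodesically convex, so it is a single
point.
\end{proof}

\section{Traces}

For $t \in \mu(p) T(\Z_p)$ with $\mu$ strict, put
$$\varphi_{\kappa}(t) = \frac{\kappa(t)}{\prod_{\alpha > 0} (1 - \alpha(t)^{-1})}.$$

\begin{lemma} \label{lem:local}
Let $\mu$ be strict and $g \in I \mu(p) I$. Then $g$ is conjugate in $G(\Q_p)$ to
an element $t \in \mu(p) T(\Z_p)$. It acts compactly on $A_{\kappa}$, with trace
$\varphi_{\kappa}(t)$.
\end{lemma}

\begin{proof}
For $x \in N(\Z_p)$ write $x g = b(x) \phi(x)$ with $b(x) \in \Bbar(\Q_p)$ and
$\phi(x) \in N(\Z_p)$. Then $(gF)(x) = \kappa(b(x)) F(\phi(x))$, and the torus part
of $b(x)$ lies in $\mu(p) T(\Z_p)$. Elements of $I$ act on $N(\Z_p)$ by integral
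power series, and $\mu(p)$ multiplies each coordinate by a positive power of $p$.
So $\phi$ is given by integral power series which are constant modulo $p$. It
follows that $g$ acts compactly and that $\phi$ has a unique fixed point. After
conjugating $g$ by $N(\Z_p)$, we may assume that this point is $1$. Then
$g \in \Bbar(\Q_p)$. Its torus part $t$ is regular, so $g$ is conjugate to $t$.

Among the polydiscs of radius $p^{-s}$, only the one containing $1$ is sent to
itself, and only this one contributes to the trace. There $g$ preserves the
filtration by order of vanishing at $1$. On the $k$th graded piece it acts as
$\kappa(t)$ times the $k$th symmetric power of the transpose of $d\phi$. Finally,
$d\phi$ is the action of $\mathrm{Ad}(g^{-1})$ on
$\mathrm{Lie}\, G/\mathrm{Lie}\, \Bbar$, with eigenvalues $\alpha(t)^{-1}$ for
$\alpha > 0$. Summing over $k$ gives the formula.
\end{proof}

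Call a $\C_p$-valued function on $G(\A_f)$ \emph{contracting} if it is a finite sum
of functions $U_{\mu} \otimes f^p$, with $\mu$ strict and $f^p$ locally constant of
compact support. Such an $f$ is biinvariant under a neat level $K' = K'^p I$. At
this level, $\mathcal{C} \otimes_{K'} A_{\kappa}$ is homotopy equivalent to a
bounded complex of finite sums of copies of $A_{\kappa}$. As we recall in the next
proof, $f$ is represented on it by a compact endomorphism. Let $\tr_{\kappa}(f)$ be
the alternating sum of the traces.

By Riesz theory \cite{serre}, the generalized eigenspace for an eigenvalue
$x \ne 0$ is a finite dimensional direct summand of the complex, and the trace is
the sum of the eigenvalues. Hence
\begin{equation} \label{eq:riesz}
\tr_{\kappa}(f) = \sum_{x \ne 0} x \sum_i (-1)^i \dim H_i(K',A_{\kappa})_{f = x},
\end{equation}
where the subscript denotes a generalized eigenspace. This is independent of $K'$.
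For contracting $f \in \TT \otimes \C_p$ it becomes
\begin{equation} \label{eq:spectral}
\tr_{\kappa}(f) = \sum_{\theta} m(\theta) \theta(f),
\end{equation}
summed over the finite slope eigensystems of weight $\kappa$ and tame level $K^p$.

Let $\cT$ be the set of $t \in \bigcup_{\mu \text{ strict}} \mu(p) T(\Z_p)$ which
are geometrically conjugate to some $\gamma \in G(\Q)$. Distinct elements of $\cT$
are not conjugate. The centralizer of $\gamma$ has a unique marking sending
$\gamma$ to $t$. By (\ref{eq:points}), the resulting $\tau$ depends only on $t$. We
denote it by $\tau_t$, the torus by $S_t$, and its splitting field by $E_t$. Let
$c: G \to G/\!/G$ be the adjoint quotient. We write $c(t)$ for the rational point
$c(\gamma)$.

\begin{prop} \label{prop:trace}
For each contracting $f$ there is a finitely supported function $a_f$ on $\cT$,
with values in the $\Q$-span of the values of $f$, which has the following
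properties.
\begin{enumerate}
\item For every weight $\kappa$, we have
$\tr_{\kappa}(f) = \sum_t a_f(t) \varphi_{\kappa}(t)$.
\item If $a_f(t) \ne 0$, then the support of $f$ contains a $G(\A_f)$-conjugate of
an element of $G(\Q)$ in the class of $t$.
\item Let $\ell \ne p$, and let $u$ be a locally constant function on
$(G/\!/G)(\Q_{\ell})$. Then $a_{(u \circ c) f}(t) = u(c(t)) a_f(t)$, where
$(u \circ c) f$ is the pointwise product.
\item Suppose that $S_t$ is generic over $\Q$. If $S_t(\R)$ is not compact, then
$a_f(t) = 0$. If it is compact, then
\begin{equation} \label{eq:orbital}
a_f(t) = \sum_{\gamma} \int_{G_{\gamma}(\Q) \backslash G(\A_f)} f(x^{-1} \gamma x)\, dx,
\end{equation}
where $\gamma$ runs over the conjugacy classes of $G(\Q)$ in the geometric class of
$t$, and $G_{\gamma}$ is the centralizer.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a neat $K'$ as above, write $G(\A_f) = \coprod G(\Q) x_j K'$, and put
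$\Gamma_j = G(\Q) \cap x_j K' x_j^{-1}$. Let $V$ be either $A_{\kappa}$ or an
algebraic representation of $G$ over $\C_p$. Then
$\mathcal{C} \otimes_{K'} V = \bigoplus_j (C_{\bullet}(\Xbar) \otimes V)_{\Gamma_j}$,
where $\gamma$ acts on the $j$th copy of $V$ through $x_j^{-1} \gamma x_j$. The
$j$th diagonal block of a double coset $K' g K'$ is the classical Hecke operator
attached to $\Xi = G(\Q) \cap x_j K' g K' x_j^{-1}$.

Replace $C_{\bullet}(\Xbar)$ by a homotopy equivalent finite free resolution of $\Z$
over $\Z[\Gamma_j]$, which exists by \cite{BS}. The double coset is then represented
by matrices with entries in $\Z[K'gK']$, independent of $V$. By
Lemma~\ref{lem:local} these are compact operators when $V = A_{\kappa}$. The entries
in the $j$th diagonal block come from $\Z[\Xi]$. Therefore the alternating trace of
$f$ is a finite sum
$$\vol(K') \sum_j \sum_{\gamma \in G(\Q)} n_j(\gamma) f(x_j^{-1} \gamma x_j)\,
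\tr(x_j^{-1} \gamma x_j \mid V),$$
with integers $n_j(\gamma)$ independent of $V$ and of the values of $f$. By
Lemma~\ref{lem:local}, every $\gamma$ which occurs is conjugate to a unique
$t \in \cT$. Let $a_f(t)$ be the sum of the coefficients
$\vol(K') n_j(\gamma) f(x_j^{-1} \gamma x_j)$ belonging to $t$. The characters of
algebraic representations span an algebra which separates semisimple classes. So
$a_f$ is determined by the Lefschetz numbers of $f$ with algebraic coefficients, and
it is independent of all choices. Statements (1), (2) and (3) follow.

For (4) we use the Lefschetz fixed point theorem for Hecke correspondences on the
compact space $\Gamma_j \backslash \Xbar$ (see \cite{bew}, and also \cite{GM}). For
algebraic $V$, it expresses the Lefschetz number of $\Xi$ as
$\sum i(\gamma) \tr(\gamma \mid V)$, summed over the $\Gamma_j$-conjugacy classes in
$\Xi$. The index $i(\gamma)$ does not depend on $V$. It vanishes if $\gamma$ has no
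fixed point in $\Xbar$, and it is the sign of $\det(1 - d\gamma)$ if the fixed set is
one nondegenerate point of $X$. We may thus compute $a_f$ with these indices in place
of the $n_j(\gamma)$. By Lemma~\ref{lem:fixed}, the indices belonging to $t$ are all
$0$ if $S_t(\R)$ is not compact, and all $1$ if it is. In the second case a conjugacy
class $\gamma$ of $G(\Q)$ contributes
$$\vol(K') \sum_{x \in G_{\gamma}(\Q) \backslash G(\A_f)/K'} f(x^{-1} \gamma x).$$
This is the integral in (\ref{eq:orbital}), since
$G_{\gamma}(\Q) \cap x K' x^{-1}$ is finite and neat, hence trivial.
\end{proof}

\section{Isolating a Conjugacy Class}

The main step does not involve the weight. Its conclusion is that, up to the centre,
only one class with a certain splitting field appears in the trace formula.

\begin{prop} \label{prop:isolate}
Let $f \in \TT \otimes \C_p$ and $P \in \Z[X^*]$ be nonzero, and let $E \supset E_0$
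be a finite Galois extension of $\Q$. Then there are a contracting $h \in \TT$ and an
element $t \in \cT$ with the following properties.
\begin{enumerate}
\item $S_t$ is generic over $E$, $P(t) \ne 0$, and $a_{fh}(t) \ne 0$.
\item Suppose that $t' \in \cT$ satisfies $a_{fh}(t') \ne 0$ and $E E_{t'} = E E_t$.
Then $t' = zt$ for some $z \in Z_K$, and $a_{fh}(t')/a_{fh}(t)$ is a positive rational
number.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be a finite set of primes outside $\Sigma$ which contains $p$ and all primes
involved in $f$. Put $n = |W| \cdot [E:\Q]$. The order of the choices matters: Steps
1--3 are carried out before any torus is selected.

\medskip
\noindent \emph{Step 1: the Hecke operator at $R$.}
Choose an injective homomorphism from $Y = \bigoplus_{\ell \in R} Y_{\ell}$ to $\R$,
and order $Y$ accordingly. Let $\beta$ be the largest element of the support of
$\widehat{f}$. Consider those $y = (y_{\ell}) \in Y$ for which $y_p$ is strict and
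every other $y_{\ell}$ is the largest member of its relative Weyl orbit. They include
all lattice points of a nonempty open cone. We can therefore find
$\mu = (\mu_{\ell}) \in nY$, with $\mu_p$ strict, such that $y = \mu - \beta$ is of
this kind.

Let $h_0$ be the product of $U_{y_p}$ and of the spherical functions whose Satake
transforms are the orbit sums of the $y_{\ell}$. The largest exponent of
$\widehat{h}_0$ is $y$. So $f_0 = f h_0$ is contracting and
\begin{equation} \label{eq:top}
\widehat{f}_0(\mu) \ne 0.
\end{equation}
Let $M \subset Y_p$ be the finite set of $p$-components of the support of
$\widehat{f}_0$. Its elements are strict.

\medskip
\noindent \emph{Step 2: linear algebra.}
Let $\cN$ be the normalizer of $\Wt$ in $\mathrm{GL}(X_* \otimes \Q)$. By Schur's
lemma it is finite modulo scalars. Choose a primitive vector $\nu \in X_*$ which is
not an eigenvector of any nonscalar element of $\cN$, and on which the characters
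occurring in $P$ take distinct values. Choose $\xi, \eta \in X^*$ with
$\la \xi,\nu \ra = 1$, with $\la \eta,\nu \ra = 0$, and with
$\la \eta, g \nu \ra \ne 0$ for all nonscalar $g \in \cN$. After adding a large
multiple of $\eta$ to $\xi$, we have
\begin{equation} \label{eq:avoid}
\la \xi, g^{-1} w \nu \ra \, g \mu_p \notin M
\quad \text{if } g \in \cN,\ w \in W \text{ and } g^{-1} w \text{ is not scalar.}
\end{equation}
Indeed, the left side is unchanged by scaling $g$, so there are only finitely many
conditions.

\medskip
\noindent \emph{Step 3: points of bounded height.}
Suppose that $\ell \in R$ and that an element of $G(\Q)$ in the class of $t' \in \cT$
is $G(\Q_{\ell})$-conjugate into the projection of the support of $f_0$ to
$G(\Q_{\ell})$. Then $\val_{\ell}(t')$ lies in a bounded set depending only on $f_0$.
Choose a bounded $\cA$-stable set $\mathcal{B} \subset X_* \otimes \R$ containing all
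vectors
$$\val_{\ell}(t') - \frac{d}{n} \sum_{i=1}^{n} \la \xi, a_i \mu_{\ell} \ra \, a_i' \nu
\qquad (a_i, a_i' \in \cA)$$
for all such $\ell$ and $t'$. Consider the points $u \in X_* \otimes \Qbar^{\times}$
satisfying the following conditions: the coordinates of $u$ have degree at most $n$,
are units away from $R$, and have absolute value one in every complex embedding; and
$\val_{\ell}(\sigma u) \in \mathcal{B}$ for all $\ell \in R$ and
$\sigma \in \Gal_{\Q}$. By Northcott's theorem they form a finite set $\Omega$. Let
$E' \supset E$ be a number field containing all their coordinates.

\medskip
\noindent \emph{Step 4: the torus and the auxiliary prime.}
Apply Lemma~\ref{lem:exist} to $E'$ and $R$ to obtain a torus $S$. For each
$\ell \in R$, fix a conjugation of $T_{\ell}$ onto $S$ over $\Q_{\ell}$, and use the
one at $p$ to mark $S$. These conjugations carry $\mu_{\ell}$ to a cocharacter
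$\mu_{\ell}' \in W \mu_{\ell}$ of $S$ which is fixed by the decomposition group of
$v_{\ell}$, and $\mu_p' = \mu_p$. Let $L$ be the compositum of $E$ and the splitting
field of $S$, and put $H = \Gal(L/\Q)$. Then $\tau$ maps $\Gal(L/E)$ isomorphically to
$W$, so $|H| = n$. Also, $\Gal_{E'}$ surjects onto $\Gal(L/E)$.

For $\ell \in R$ and $\sigma \in H$ define the integer
$$x_{\ell}(\sigma) = \frac{d}{n} \la \xi, \tau(\sigma)^{-1} \mu_{\ell}' \ra.$$
Let $\tau'$ be any absolutely irreducible representation of $H$ on $X_* \otimes \Q$.
Schur's orthogonality relations give, for $v \in X_*$,
\begin{equation} \label{eq:schur}
\sum_{\sigma \in H} x_{\ell}(\sigma) \tau'(\sigma) v =
\begin{cases}
\la \xi, g^{-1} v \ra \, g \mu_{\ell}' & \text{if } \tau' = g \tau g^{-1}
\text{ with } g \in \mathrm{GL}(X_* \otimes \Q), \\
0 & \text{if } \tau' \not\simeq \tau.
\end{cases}
\end{equation}
The function $x_{\ell}$ is left invariant under the decomposition group of
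$v_{\ell}$. Hence there is a fractional ideal $\mathfrak{a}$ of $L$, supported above
$R$, with $v_{\ell}(\sigma \mathfrak{a}) = x_{\ell}(\sigma)$ for all $\ell \in R$ and
$\sigma \in H$.

Let $\Sigma'$ consist of $\Sigma$ and the finitely many other primes $\ell \notin R$
at which the maximal compact subgroup of $S(\Q_{\ell})$ is not contained in
$K_{\ell}$. Let $\mathfrak{m}$ be a high power of the product of the primes in
$\Sigma'$. Every ray class of $L$ modulo $\mathfrak{m}$ contains infinitely many primes
of degree one. So we can write
$$\mathfrak{a} \mathfrak{q} = (b), \qquad b \equiv 1 \bmod \mathfrak{m},$$
where $\mathfrak{q}$ lies above a prime $q \notin R \cup \Sigma'$ which splits
completely in $L$ and divides no nonzero coefficient of $P$. No choice has yet depended
on the embedding of $\Qbar$ at $q$, so we may take it to induce $\mathfrak{q}$.

For $\tau': H \to \cA$ and $v \in X_*$ put
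$$\mathrm{Nm}_{\tau'}(v) = \prod_{\sigma \in H} \tau'(\sigma) v \otimes \sigma(b)
\ \in X_* \otimes L^{\times}.$$
This point satisfies (\ref{eq:points}) for $\tau'$. Its coordinates are units away from
$R \cup \{q\}$. Its image under $\val_q$ is $v$, and its image under $\val_{\ell}$, for
$\ell \in R$, is the left side of (\ref{eq:schur}).

Let $t = \mathrm{Nm}_{\tau}(\nu)$, and let $\gamma \in S(\Q) \subset G(\Q)$ be the
corresponding element. Then $\val_{\ell}(t) = \mu_{\ell}'$ for $\ell \in R$, and
$\val_q(t) = \nu$. In particular $t \in \cT$ and $\tau_t = \tau$. The terms of $P(t)$
have distinct $q$-adic valuations, so $P(t) \ne 0$.

If $\mathfrak{m}$ is divisible enough, $\gamma$ is as close to $1$ as we please at the
primes of $\Sigma'$. We may therefore assume that
\begin{equation} \label{eq:level}
\gamma \in K_{\Sigma} \prod_{\ell \notin \Sigma \cup R \cup \{q\}} K_{\ell}.
\end{equation}
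If $z \in G(\Q)$ is central and not in $Z_K$, then $c(z)$ lies outside the compact set
$c(K_{\Sigma})$. So we may also assume that
\begin{equation} \label{eq:centre}
c(z \gamma) \notin c(K_{\Sigma}) \quad \text{for all such } z.
\end{equation}
The group $G$ splits at $q$. Let $h_q \in \cH_q$ have Satake transform the sum of the
orbit $W \nu$, and put $h = h_0 h_q$.

\medskip
\noindent \emph{Step 5: the other classes.}
Let $t'$ be as in (2), and put $\tau' = \tau_{t'}$. Then $\tau'$ factors through $H$ and
embeds $\Gal(L/E)$ in $W$. By counting, $\tau'(\Gal(L/E)) = W$. So $S_{t'}$ is generic
over $E'$, and $\tau'(H) = \Wt$. Proposition~\ref{prop:trace}(4) shows that
$S_{t'}(\R)$ is compact. The torus $S_{t'}$ splits at $q$, so (\ref{eq:orbital}) and
(\ref{eq:satake}) give $\val_q(t') = w \nu$ for some $w \in W$. By
Proposition~\ref{prop:trace}(2) and Lemma~\ref{lem:local}, the coordinates of $t'$ are
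units away from $R \cup \{q\}$, and $\val_p(t') \in M$. Now put
$$u = t' \cdot \mathrm{Nm}_{\tau'}(w \nu)^{-1} \in S_{t'}(\Q).$$
We have $\val_q(u) = 0$, and $\val_{\ell}(u) \in \mathcal{B}$ for $\ell \in R$. By
(\ref{eq:points}), the same holds for all Galois conjugates of $u$. The coordinates of
$u$ lie in $L$, and they have absolute value one in every complex embedding because
$S_{t'}(\R)$ is compact. Thus $u \in \Omega$.

It follows that $u$ is fixed by $\Gal_{E'}$, and hence by $\tau'(\Gal_{E'}) = W$. So
$\alpha^{\vee}(\alpha(u)) = 1$ for every root $\alpha$. Coroots are primitive in $X_*$,
since $G$ is simply connected. Therefore $u$ is a central element $z$ of $G(\Q)$. In
particular $\val_p(u) = 0$, that is,
$$\sum_{\sigma \in H} x_p(\sigma) \tau'(\sigma) w \nu = \val_p(t') \in M.$$
Since $0 \notin M$, formula (\ref{eq:schur}) gives $\tau' = g \tau g^{-1}$ for some $g$.
Both representations have image $\Wt$, so $g \in \cN$. By (\ref{eq:avoid}), $g^{-1} w$ is
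scalar. Hence $\tau' = w \tau w^{-1}$ and $\val_p(t') = w \mu_p$. Both $\val_p(t')$ and
$\mu_p$ are strict, so $w = 1$. We conclude that $\tau' = \tau$ and $t' = zt$. Finally,
$z \in Z_K$ by (\ref{eq:centre}) and Proposition~\ref{prop:trace}(2).

\medskip
\noindent \emph{Step 6: positivity.}
Let $z \in G(\Q)$ be central, and let $\gamma' \in G(\Q)$ be geometrically conjugate to
$z \gamma$. As recalled in Section~\ref{sec:oc}, $\gamma'$ is then conjugate to
$z \gamma$ in $G(\Q_{\ell})$ for $\ell \in R \cup \{q\}$. The term of $\gamma'$ in
(\ref{eq:orbital}) is a positive volume times an adelic orbital integral. At
$R \cup \{q\}$, that integral is a positive multiple of $\widehat{f}_0(\mu)$, by
(\ref{eq:satake}) and Lemma~\ref{lem:local}. At the remaining primes we integrate a
characteristic function. Thus
$$a_{fh}(zt) = C_z \cdot \widehat{f}_0(\mu)$$
with $C_z$ a nonnegative rational number. By (\ref{eq:level}), the term of $\gamma$
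itself makes $C_1$ positive. Together with (\ref{eq:top}) and Step 5, this proves (1) and
(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\chi = \lambda + \rho$, and let $W_{\chi}$ be its stabilizer in $W$. We first find
an irreducible complex representation $\pi$ of $W$ such that:
\begin{enumerate}
\item[(i)] $\pi$ has a nonzero vector on which $W_{\chi}$ acts by the sign character;
\item[(ii)] $\ker \pi$ contains no nontrivial normal subgroup of $\Wt$.
\end{enumerate}
In case (a), take any irreducible constituent of $X^* \otimes \C$. Then (i) is vacuous,
and (ii) holds because the sum of the $\Wt$-conjugates of $\pi$ is faithful. In case (b),
take $\pi = \sgn \otimes (X^* \otimes \C)$. The vector $\chi$ gives (i). A nontrivial
element of $\ker \pi$ would have to be $-1 \in W$, with $d$ odd, and this occurs only for
the excluded types.

The characters of $W$ are integer valued. Put
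$$P = \sum_{w \in W} \sgn(w)\, \tr\, \pi(w) \, [w \chi] \in \Z[X^*].$$
By (i) the coefficient of $\chi$ is positive, so $P \ne 0$.

Suppose that $f \ne 0$ and that $\theta(f) = 0$ whenever $m(\theta) \ne 0$. By
(\ref{eq:spectral}),
\begin{equation} \label{eq:vanish}
\tr_{\kappa}(fh) = 0 \quad \text{for every contracting } h \in \TT.
\end{equation}
Let $\Delta = \sum_w \sgn(w) [w \rho]$ be the Weyl denominator. For $t \in \cT$ with
$\val_p(t) = \mu$, we have
\begin{equation} \label{eq:phi}
\varphi_{\kappa}(t) = \epsilon(t) \frac{\chi(t)}{\Delta(t)}, \qquad
\epsilon(t) = p^{-\la \lambda,\mu \ra} \psi(t \mu(p)^{-1}).
\end{equation}
So $\tr_{\kappa}$ takes algebraic values on contracting elements of
$\TT \otimes \Qbar$. Expand $f$ in a basis of $\C_p$ over $\Qbar$. Each component again
satisfies (\ref{eq:vanish}). We may thus assume that $f \in \TT \otimes E$, where $E$ is a
finite Galois extension of $\Q$ containing $E_0$ and the values of $\psi$.

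Take $h$ and $t$ from Proposition~\ref{prop:isolate}, and write $\tau = \tau_t$. Define an
$E$-linear map $e: \Qbar \to \Qbar$ by
$$e(x) = \int_{\Gal_E} \tr\, \pi(\tau(\sigma)) \, \sigma(x) \, d\sigma,$$
using the Haar probability measure. The integral is a finite sum.

Let $t' \in \cT$. By (\ref{eq:phi}), $\varphi_{\kappa}(t')$ lies in $E E_{t'}$. The group
$J = \tau(\Gal_{E E_{t'}})$ is contained in $W$ and is normal in $\Wt$. If $J \ne 1$, then
$\pi$ has no $J$-invariants, by (ii) and irreducibility. Integrating first over
$\Gal_{E E_{t'}}$, we find that $e(\varphi_{\kappa}(t')) = 0$. If $J = 1$, then
$E E_t \subset E E_{t'}$. In that case the two fields are equal, because
$$[E E_{t'} : E] \le |W| = [E E_t : E].$$

Now apply $e$ to Proposition~\ref{prop:trace}(1), whose coefficients $a_{fh}(t')$ lie in
$E$. By Proposition~\ref{prop:isolate}(2), only the terms $t' = zt$ with $z \in Z_K$
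survive. For these, $\varphi_{\kappa}(zt) = \kappa(z) \varphi_{\kappa}(t) = \varphi_{\kappa}(t)$.
Hence
$$e(\tr_{\kappa}(fh)) = C \cdot a_{fh}(t) \cdot e(\varphi_{\kappa}(t))$$
for a positive rational number $C$. If $\sigma \in \Gal_E$ and $\tau(\sigma) = w$, then
(\ref{eq:points}) gives $\sigma(\chi(t)) = (w\chi)(t)$ and
$\sigma(\Delta(t)) = \sgn(w) \Delta(t)$. Therefore
$$e(\varphi_{\kappa}(t)) = \frac{\epsilon(t) P(t)}{|W| \, \Delta(t)} \ne 0.$$
This contradicts (\ref{eq:vanish}), and proves the first assertion.

Any finite set of eigensystems is annihilated by a nonzero polynomial in $U_{\mu}$, for
$\mu$ strict. So there are infinitely many. Their slopes are unbounded because $U_{\mu}$
acts compactly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By hypothesis $\ell_0 \in \Sigma$. Apply Proposition~\ref{prop:isolate} with $P = 1$ and
$E = E_0$, to obtain $h$ and $t$ with $a_{fh}(t) \ne 0$. The points $c(t')$, for $t'$ in the
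finite support of $a_{fh}$, are distinct. Let $u$ be the characteristic function of a compact
open subset of $(G/\!/G)(\Q_{\ell_0})$ which contains $c(t)$ and none of the others. Put
$f' = (u \circ c) \cdot (fh)$. By Proposition~\ref{prop:trace}(1) and (3),
$$\tr_{\kappa}(f') = a_{fh}(t) \varphi_{\kappa}(t) \ne 0.$$
The function $f'$ is biinvariant under a neat level $K'$ obtained by shrinking $K$ at
$\ell_0$. By (\ref{eq:riesz}), it has a nonzero eigenvalue on $H_*(K',A_{\kappa})$, with finite
dimensional generalized eigenspace. At level $K'$, the operator $f'$ is the product of the Hecke
operator $fh$, acting away from $\Sigma$, and an operator at $\Sigma$ which commutes with $\TT$.
So this eigenspace is stable under $\TT$, and $fh$ is invertible on it. Any eigensystem $\theta$
occurring there satisfies $\theta(f) \ne 0$ and $\theta(h) \ne 0$. Since $h$ is contracting,
$\theta$ has finite slope.
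\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AS}
A.~Ash, G.~Stevens,
$p$-adic deformations of arithmetic cohomology, preprint (2008).

\bibitem{bew}
J.~Bewersdorff,
\emph{Eine Lefschetzsche Fixpunktformel f\"ur Hecke-Operatoren},
Bonner Math. Schriften \textbf{164} (1985).

\bibitem{BS}
A.~Borel, J.-P.~Serre,
Corners and arithmetic groups,
Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{cartier}
P.~Cartier,
Representations of $p$-adic groups: a survey,
Proc. Sympos. Pure Math. \textbf{33}, Part 1 (1979), 111--155.

\bibitem{chenevier}
G.~Chenevier,
Familles $p$-adiques de formes automorphes pour $\mathrm{GL}_n$,
J. Reine Angew. Math. \textbf{570} (2004), 143--217.

\bibitem{coleman}
R.~Coleman,
$p$-adic Banach spaces and families of modular forms,
Invent. Math. \textbf{127} (1997), 417--479.

\bibitem{CM}
R.~Coleman, B.~Mazur,
The eigencurve,
London Math. Soc. Lecture Note Ser. \textbf{254} (1998), 1--113.

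\bibitem{emerton}
M.~Emerton,
On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms,
Invent. Math. \textbf{164} (2006), 1--84.

\bibitem{GM}
M.~Goresky, R.~MacPherson,
The topological trace formula,
J. Reine Angew. Math. \textbf{560} (2003), 77--150.

\bibitem{hansen}
D.~Hansen,
Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality,
J. Reine Angew. Math. \textbf{730} (2017), 1--64.

\bibitem{LV}
E.~Lindenstrauss, A.~Venkatesh,
Existence and Weyl's law for spherical cusp forms,
Geom. Funct. Anal. \textbf{17} (2007), 220--251.

\bibitem{LTXZ}
R.~Liu, N.~X.~Truong, L.~Xiao, B.~Zhao,
Slopes of modular forms and geometry of eigencurves,
arXiv:2302.07697.

\bibitem{PR}
G.~Prasad, A.~Rapinchuk,
Existence of irreducible $\R$-regular elements in Zariski-dense subgroups,
Math. Res. Lett. \textbf{10} (2003), 21--32.

\bibitem{serre}
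J.-P.~Serre,
Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques,
Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

\bibitem{urban}
E.~Urban,
Eigenvarieties for reductive groups,
Ann. of Math. \textbf{174} (2011), 1685--1784.

\bibitem{wang}
L.~Wang,
The local and global ghost theorems in the non-generic case,
arXiv:2609.16714.

\bibitem{ye}
L.~Ye,
Slopes in eigenvarieties for definite unitary groups,
Compos. Math. \textbf{160} (2024), 52--89.

\end{thebibliography}
\end{document}
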